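# Power operations in Morava $E$-theory and spaces with polynomial cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the nondegenerate systems of power operations on a power series ring over Morava $E$-theory, at every prime and every height $n\ge 2$. Each is the ring of invariants of a finite $p$-adic reflection group acting on the $E$-cohomology of the classifying space of a torus. Each also comes from a space, which has polynomial cohomology and is unique, apart from one exceptional factor when $p=n=2$. No Adams operations, stabilizer action or Chern character are assumed. The proof finds a torus at height one and descends it to the Lubin–Tate ring.

## 1. Introduction and outline

Strickland's theorem [St2] identifies the Morava $E$-theory of a symmetric group, modulo transfers, with the ring of functions on a scheme of subgroups of the formal group $\mathbb G$. Power operations therefore become descent data for isogenies of $\mathbb G$. Rezk [Re1] organized this structure into the notion of a $\mathbb T$-algebra. The ring $\pi_0$ of any $K(n)$-local commutative $E$-algebra is a $\mathbb T$-algebra, and so is $E^0(Y)$ for any space $Y$.

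Much work, including that of Schlank and Stapleton [SS], starts with a space and describes its $E$-cohomology in terms of $\mathbb G$. We study the converse problem. If a ring carries power operations, must it be built from $\mathbb G$, and must it come from a space?

For polynomial algebras over the Steenrod algebra this is Steenrod's problem. Adams and Wilkerson [AW] showed how to produce a torus and a Weyl group from the Steenrod operations. Realization and uniqueness were settled through [DMW, No] and the classification of $p$-compact groups [AGMV, AG]. At height one, power operations alone give no such rigidity, since a $\mathbb T$-algebra structure is then an arbitrary lift of Frobenius. We show that rigidity appears at height two.

Let $E$ be Morava $E$-theory of height $n\ge2$ over an algebraically closed field of characteristic $p$. Let $A=E^0[[x_1,\dots,x_r]]$, with $r\ge1$, be a $\mathbb T$-algebra. It has a unique augmentation compatible with the operations, and we choose the $x_i$ to generate its kernel. Consider the additive power operation
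$$P\colon A\longrightarrow \bigl(E^0(B\Sigma_p)/I_{tr}\bigr)[[x_1,\dots,x_r]].$$
We call $A$ **nondegenerate** if the Jacobian $\det(\partial P(x_i)/\partial x_j)|_{x=0}$ is not divisible by $p$.

**Theorem A.** *The $\mathbb T$-algebra $A$ is nondegenerate if and only if*
$$A\cong E^0(BT)^W$$
*for a $p$-complete torus $T$ of rank $r$ and a finite subgroup $W\subset GL_r(\mathbb Z_p)$. The isomorphisms $E^0(BT)^W\to E^0(BT)^{W'}$ between two such algebras are the maps induced by elements of $GL_r(\mathbb Z_p)$ conjugating $W$ to $W'$.*

Let $\mathcal P$ be the class of simply connected $p$-complete spaces whose $\mathbb Z_p$-cohomology is polynomial on finitely many even generators. When $p=n=2$, we also allow products with copies of the Dwyer–Wilkerson space $BDI(4)$. We omit the contractible space.

**Theorem B.** *Every nondegenerate $\mathbb T$-algebra structure on a power series ring is $E^0(Y)$ for some $Y\in\mathcal P$, and every $Y\in\mathcal P$ gives such a structure. For $Y,Y'\in\mathcal P$, homotopy classes of equivalences $Y\to Y'$ correspond bijectively to isomorphisms of $\mathbb T$-algebras $E^0(Y')\to E^0(Y)$.*

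**Corollary.** *In each rank there are finitely many nondegenerate structures up to isomorphism. Each admits a compatible action of the Morava stabilizer group. The list is the same at all heights $n\ge2$, except for the factors $BDI(4)$ at $p=n=2$.*

The hypothesis cannot be dropped. Every Frobenius lift on a power series ring over the Witt vectors gives, by extension of scalars, a $\mathbb T$-algebra with Jacobian divisible by $p$. We do not classify degenerate structures, and we classify $\mathbb T$-algebras rather than $E_\infty$-rings.

Here is the method. As in [SS], we compare two rings inside a larger one and settle integrality at height one. Since no group or space is given, class functions are not available, and we use the generic point of the special fiber of Lubin–Tate space instead. There the operation for the connected subgroup of order $p$ is a Frobenius lift. Because $n\ge2$, there are also étale subgroups. Their operations produce a dense set of preimages of the origin. At a general such point the Frobenius lift is that of a formal torus. The étale operations carry this torus to the origin, where it is a Galois cover. A rigidity theorem for modules then descends the cover to $E^0$.

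Several ingredients have well-known sources. Canonical coordinates go back to Serre and Tate; see [Ka, Mo]. The determinant of a divided Frobenius lift is used in [MS]. Our argument with totally invariant subvarieties is adapted from complex dynamics. The expectation that commuting maps come from groups appears in [Lu] and [DS].

*Outline.* Section 2 recalls power operations and introduces the height one point. Section 3 proves the descent theorem for modules. Section 4 treats Frobenius lifts on power series rings, and Section 5 constructs the torus at height one. Theorems A and B are proved in Sections 6 and 7.

## 2. From $E$-theory to Frobenius lifts

### 2.1. Recollections

Let $k$ be the residue field and write $\mathbb W$ for Witt vectors. Put
$$\mathcal O=E^0=\mathbb W(k)[[u_1,\dots,u_{n-1}]],$$
with maximal ideal $\mathfrak m$. We may take $\mathbb G$ to deform the Honda formal group and to be defined over $\mathbb Z_p[[u_1,\dots,u_{n-1}]]$. Let $\sigma$ be the automorphism of $\mathcal O$ that fixes the $u_i$ and is the $n$th power of Frobenius on $\mathbb W(k)$.

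By [St1, St2], the ring $S_j=E^0(B\Sigma_{p^j})/I_{tr}$ classifies subgroups of $\mathbb G$ of order $p^j$. It is local with residue field $k$, and finite free over $\mathcal O$ via its structure map $s$. A second map $t\colon\mathcal O\to S_j$ classifies the quotient by the universal subgroup.

For a ring map $g\colon\mathcal O\to R$, write $\mathbb G_g$ and $M_g$ for the base changes of the $p$-divisible group $\mathbb G$ and of a module $M$. A finite locally free subgroup $H\subset\mathbb G_g$ determines, through $t$, a map $g/H\colon \mathcal O\to R$ with $\mathbb G_{g/H}=\mathbb G_g/H$.

An **isogeny module** is an $\mathcal O$-module $M$ with $R$-linear maps $P_H\colon M_{g/H}\to M_g$, compatible with base change, such that
$$P_0=1,\qquad P_{H'}=P_H\,P_{H'/H}\quad\text{for }H\subset H'.$$
The universal cases are $t$-linear maps $P_j\colon M\to S_j\otimes_sM$, and $P_1$ is the operation $P$ of the introduction.

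By [Re1, Theorems A and B], a torsion-free $\mathbb T$-algebra in even degrees is a commutative algebra in isogeny modules satisfying the **Frobenius congruence**: if $pR=0$ and $H$ is the kernel of Frobenius, then $P_H$ is the relative Frobenius.

We need two examples. The first is the module $\omega$ of invariant differentials of $\mathbb G$. The second is
$$\mathcal B=E^0(BT)=\mathcal O[[y_1,\dots,y_r]],$$
the ring of functions on $\mathbb G^r$, on which $GL_r(\mathbb Z_p)$ acts. In both, $P_H$ is pullback along the quotient isogeny [An].

The subgroup $\mathbb G[p]$ gives a $\sigma$-linear operator $\Psi$ on every isogeny module. Multiplication by $p$ commutes with all isogenies, so $P_j\Psi=(\sigma\otimes\Psi)P_j$. Here $\sigma$ acts on $S_j$ through the coefficients $\mathbb W(k)$.

Now let $A=\mathcal O[[x_1,\dots,x_r]]$ be a $\mathbb T$-algebra. There is a unique map of $\mathbb T$-algebras $A\to\mathcal O$, by the cofreeness of $\mathcal O$ ([BSY, Theorem 3.4], [Re2]). We arrange that its kernel is $I=(x_1,\dots,x_r)$. The Frobenius congruence gives $\Psi(x_i)\equiv x_i^{p^n}\pmod{\mathfrak m}$. Hence $A/\Psi^j(I)A$ is finite free over $\mathcal O$.

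### 2.2. The height one point

Let $K$ be the fraction field of $\mathcal O/p$, and let $\Lambda_0$ be the completion of $\mathcal O_{(p)}$. Over $\Lambda_0$ the identity component $C_j\subset\mathbb G[p^j]$ is of multiplicative type and has order $p^j$. Since $C_1$ lifts the kernel of Frobenius, the map classifying $\mathbb G/C_1$ extends to a Frobenius lift $\varphi$ on $\Lambda_0$.

There is a unique $\varphi$-equivariant map
$$\Lambda_0\longrightarrow\Lambda:=\mathbb W(\bar K)$$
lifting $K\subset\bar K$, and it is faithfully flat. For a finitely generated reflexive $\mathcal O$-module $M$ it follows that
$$M=M[1/p]\cap M_\Lambda. \tag{1}$$

For an isogeny module $M$, the map $P_{C_1}$ gives a $\varphi$-linear operator on $M_{\Lambda_0}$ and $M_\Lambda$, again denoted $\varphi$. Its $j$th iterate comes from $P_{C_j}$. If $M$ is a $\mathbb T$-algebra, then $\varphi$ is a Frobenius lift.

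Choose an extension of $\sigma$ to $\bar K$, and hence to $\Lambda$. Then $\Psi$ acts on $M_\Lambda$ and commutes with $\varphi$. The chain $C_1\subset\mathbb G[p]$ gives a factorization
$$\Psi=\varphi V\quad\text{on }M_\Lambda .$$
The operator $V$ comes from the étale group $\mathbb G[p]/C_1$, and is semilinear for the automorphism $\varphi^{-1}\sigma$ of $\Lambda$. It commutes with $\varphi$ whenever $\varphi$ is injective.

On $\omega_\Lambda$ the operator $V$ is bijective and $\Psi$ is $p$ times a bijection. By Lang's theorem, $\omega_\Lambda$ has a generator $e$ with $\varphi(e)=pe$.

**Lemma 2.1.** *Let $g\colon\mathcal O\to\bar K$ have kernel $(p)$, and let $H\subset\mathbb G_g$ be étale of order $p$. Then $A$ is nondegenerate if and only if $P_H$ is invertible on $I/I^2$. In that case $V$ is bijective on $(A/I^N)_\Lambda$ for all $N$.*

*Proof.* In a $p$-typical coordinate, $S_1=\mathcal O[[z]]/f(z)$, where $f(y^{p-1})=[p](y)/y$. Modulo $p$ we have $f=zf_1$, with $f_1(0)$ a unit multiple of $u_1$. Thus $S_1/p$ is reduced with two components. On the component $z=0$ the subgroup is the kernel of Frobenius, and the Jacobian vanishes. So $A$ is nondegenerate exactly when the Jacobian is nonzero in the domain $S'=S_1/(p,f_1)$. The map classifying $H$ embeds $S'$ in $\bar K$. This proves the first claim.

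The map $t\colon\mathcal O\to S_1$ is finite. Indeed, for the universal subgroup $H_1$, the group $\mathbb G[p]/H_1$ is classified by a map $S_{n-1}\to S_1$ whose image is finite over $t(\mathcal O)$ and contains $s(\mathcal O)$. By dimension, $t$ embeds $\mathcal O/p$ in $S'$. Hence $g/H$ again has kernel $(p)$.

Over $\bar K$ the group $\mathbb G[p]/C_1$ has a filtration with étale quotients of order $p$. Applying the first claim repeatedly shows that $V$ is bijective on $(I/I^2)_{\bar K}$. It is therefore bijective on each $(I^i/I^{i+1})_\Lambda$. ∎

## 3. Descent for isogeny modules

The goal of this section is to show that certain isogeny modules, and all maps between them, can be recovered from the single operator $\varphi$ over $\Lambda$.

**Lemma 3.1.** *Let $N$ be a finitely generated isogeny module on which $\Psi$ is bijective. Then $N\cong\mathcal O\otimes_{\mathbb Z_p}N_0$ for a $\mathbb Z_p$-module $N_0$ whose elements are fixed by all $P_j$.*

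*Proof.* For $H$ of order $p^j$, consider the chain $0\subset H\subset\mathbb G[p^j]\subset p^{-j}H$. Both composites of two consecutive operations are base changes of $\Psi^j$, so they are invertible. Hence $P_H$ is invertible.

Let $R$ be an Artinian local ring with residue field $k$. Consider local maps $g\colon\mathcal O\to R$ that induce a power $\mathrm{Frob}^{a(g)}$ on $k$. By rigidity [Ka, Lemma 1.1.3], any two such maps $g,g'$ are joined by a unique quasi-isogeny $\mathbb G_g\to\mathbb G_{g'}$ lifting $\mathrm{Frob}^{a(g')-a(g)}$. For large $i$ its multiple by $p^i$ is an isogeny, whose kernel $H$ satisfies $g/H=g'\sigma^i$. Define
$$\epsilon_{g,g'}=P_H\circ P_{\mathbb G_{g'}[p^i]}^{-1}\colon N_{g'}\longrightarrow N_g .$$
Since multiplication by $p$ is central, this isomorphism is independent of $i$, and $\epsilon_{g,g'}\epsilon_{g',g''}=\epsilon_{g,g''}$. It commutes with base change and equals $P_H$ when $g'=g/H$. Passing to the limit, the same holds over complete Noetherian local rings with residue field $k$.

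Let $g_0\colon\mathcal O\to\mathbb W(k)\subset\mathcal O$ send the $u_i$ to zero, and let $F$ be the Witt vector Frobenius. Then $\epsilon_{g_0,Fg_0}$ is an $F$-linear bijection of the $\mathbb W(k)$-module $N/(u_1,\dots,u_{n-1})N$. By Lang's theorem this module is $\mathbb W(k)\otimes N_0$, where $N_0$ is the module of fixed vectors. So $\epsilon_{1,g_0}$ identifies $\mathcal O\otimes N_0$ with $N$.

For $v\in N_0$, put $\tilde v=\epsilon_{1,g_0}(v)$. Over $S_j$ we have $tg_0=sF^jg_0$, and therefore
$$P_j(\tilde v)=\epsilon_{s,t}\,\epsilon_{t,tg_0}(v)=\epsilon_{s,sg_0}\,\epsilon_{sg_0,sF^jg_0}(v)=1\otimes\tilde v.\qquad∎$$

**Definition 3.2.** An isogeny module $M$ is **cellular** if it is finitely generated and reflexive, $V$ is bijective on $M_\Lambda$, and $M_\Lambda[1/p]$ has a basis of vectors $m_i$ with $\varphi(m_i)=p^{d_i}m_i$ for integers $d_i$.

By the Dieudonné–Manin theorem, the last condition passes to $\varphi$-stable subquotients of $M_\Lambda[1/p]$.

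**Proposition 3.3.** *If $M$ is cellular, then $M[1/p]\cong\bigoplus_i\omega^{d_i}[1/p]$ as an isogeny module.*

*Proof.* We use induction on the rank. Let $d$ be the least $d_i$, and put $N=M\otimes\omega^{-d}$. This is a lattice in the isogeny module $N[1/p]$.

*Step 1: the operations have bounded denominators.* We claim that $p^cP_j(N)\subset S_j\otimes N$ for some $c$ independent of $j$. By (1), this may be checked over the local factors of $\Lambda_0\otimes S_j$. There the identity component of the universal subgroup $H$ is some $C_a$, and $P_H=P_{C_a}P_{H/C_a}$. The second factor preserves $N$, because an étale isogeny is invertible on $\omega$. The first is a base change of $\varphi^a$. The iterates of $\varphi$ have bounded denominators on $N_\Lambda$ because $d_i-d\ge0$.

*Step 2: a stable lattice.* Put
$$N'=\{m\in N: P_j(m)\in S_j\otimes N\text{ for all }j\}.$$
It contains $p^cN$. For $m\in N'$, write $P_i(m)=\sum e_\nu\otimes m_\nu$ in an $\mathcal O$-basis $e_\nu$ of $S_i$. The composition law shows that $\sum P_j(m_\nu)\otimes e_\nu$ is a base change of $P_{i+j}(m)$. So each $P_j(m_\nu)$ is integral, and $N'$ is an isogeny module. The operator $V$ is bijective on $N_\Lambda$ and preserves the finite colength submodule $N'_\Lambda$. It is therefore bijective on $N'_\Lambda$.

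*Step 3: a decomposition.* Fitting's lemma on the modules $N'/\mathfrak m^iN'$ gives
$$N'=N^b\oplus N^{nil},$$
where $\Psi$ is bijective on $N^b$ and topologically nilpotent on $N^{nil}$. The $P_j$ are continuous and commute with $\Psi$, so both summands are isogeny modules.

*Step 4: $N^b$ is nonzero.* The operator $\varphi$ fixes a vector of $N'_\Lambda$ that is not divisible by $p$. Since $\Psi^i=\varphi^iV^i$ and $V$ is bijective, $\Psi$ is not nilpotent on $K\otimes N'$. Let $Q\ne0$ be the quotient of $K\otimes N'$ by the vectors killed by a power of $\Psi$. Both $\Psi$ and $\varphi$ act on $Q$. The first is bijective. The image of the second spans $Q$, since $\Psi=\varphi V$.

Let $\alpha,\beta\in K^\times$ be the determinants of $\Psi$ and $\varphi$ in a basis of $Q$. The relation $\Psi\varphi=\varphi\Psi$ gives
$$\alpha\,\sigma(\beta)=\beta\,\alpha^p .$$
The $\mathfrak m$-adic order is a $\sigma$-invariant valuation on $K$, so $\alpha$ has order zero. Hence $\det\Psi^i$ has order zero for all $i$. If $N^b$ were zero, $\Psi$ would be topologically nilpotent on the image of $N'$ in $Q$, and these orders would tend to infinity.

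By Lemma 3.1, $N^b$ is a nonzero sum of copies of $\mathcal O$. Thus $M[1/p]=\omega^d[1/p]^{\oplus a}\oplus M''$ with $a>0$. The isogeny module $M\cap M''$ is saturated in $M$, so it is reflexive and cellular. Induction applies to it. ∎

**Corollary 3.4.** *Let $M$ and $M'$ be cellular. Every linear $\varphi$-equivariant map $M_\Lambda[1/p]\to M'_\Lambda[1/p]$ is the base change of a unique map of isogeny modules $M[1/p]\to M'[1/p]$. If the first map sends $M_\Lambda$ into $M'_\Lambda$, then the second sends $M$ into $M'$.*

*Proof.* The equivariant maps $\omega^a_\Lambda[1/p]\to\omega^b_\Lambda[1/p]$ are the scalars $\mathbb Q_p$ if $a=b$, and zero otherwise. The first claim now follows from Proposition 3.3, and the second from (1). ∎

## 4. Frobenius lifts on power series rings

In this section $D=\Lambda[[x_1,\dots,x_r]]$ carries a Frobenius lift $\varphi$ extending that of $\Lambda$. We show that a finite, generically étale cover of $D$ by a formal torus is Galois.

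By the universal property of Witt vectors, $D$ has a unique equivariant augmentation to $\Lambda$. We will also use the following observation.

$(*)$ *Two equivariant maps between such rings that agree modulo $p$ are equal.*

Indeed, suppose that $f-f'=p^me$ with $m\ge1$. Since $\varphi(a)\equiv a^p\pmod p$, we have $f(\varphi a)\equiv f'(\varphi a)\pmod{p^{m+1}}$. Thus $e(a)^p\equiv0\pmod p$, and so $f\equiv f'\pmod{p^{m+1}}$.

Write $\varphi(x_i)=x_i^p+p\theta_i$ and define
$$h=\det\bigl(p^{-1}\partial\varphi(x_i)/\partial x_j\bigr)\bmod p .$$
The form $h\,dx_1\cdots dx_r=\bigwedge_i(x_i^{p-1}dx_i+d\theta_i)$ differs from $(x_1\cdots x_r)^{p-1}dx_1\cdots dx_r$ by an exact form. So the coefficient of $(x_1\cdots x_r)^{p-1}$ in $h$ is $1$, and $h\neq0$. We call $D$ **ordinary** if $h$ is a unit.

The standard ordinary ring is
$$C=\Lambda[[q_1-1,\dots,q_r-1]],\qquad \varphi(q_i)=q_i^p .$$
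The group $GL_r(\mathbb Z_p)$ acts on it by monomial substitutions.

**Lemma 4.1.** *Suppose that $D$ is ordinary, with augmentation ideal $J$. Then $D\cong C$ equivariantly. A solution $q\in1+J$ of $\varphi(q)=q^p$ is determined by its class modulo $J^2$.*

*Proof.* The operator $p^{-1}\varphi$ is bijective on $J/J^2$, so it fixes a basis. Start with $q\in 1+J$ whose linear term is one of these basis vectors. Suppose that $\varphi(q)-q^p\in J^N$ with $N\ge2$. This difference is divisible by $p$, so it equals $pb$ with $b\in J^N$. Adding $c\in J^N$ to $q$ changes $b$ by $-(1-p^{-1}\varphi)c$ modulo $J^{N+1}$.

On $J^N/J^{N+1}$ the operator $\varphi$ is divisible by $p^N$, so $1-p^{-1}\varphi$ is bijective. Thus there is a unique correction at each stage. The resulting $r$ solutions are the $q_i$. ∎

A **chart** for $D$ is a finite equivariant $\Lambda$-algebra map $\pi\colon D\to C$ whose Jacobian is nonzero modulo $p$. It makes $C$ a free $D$-module, of a rank that we denote $\deg\pi$.

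**Proposition 4.2.** *Let $\pi$ and $\pi'$ be charts for $D$. Exactly $\deg\pi'$ elements $w\in GL_r(\mathbb Z_p)$ satisfy $w\pi'=\pi$. In particular, $\pi(D)=C^W$, where $W$ is the finite group of elements with $w\pi=\pi$.*

*Proof.* Let $\tilde D$ and $\tilde C$ be the completed localizations at $(p)$. Each chart makes $\tilde C$ a finite unramified extension of $\tilde D$. Choose a finite unramified extension $U$ of $\tilde C$ for which there are $\deg\pi'$ embeddings $b\colon\tilde C\to U$ with $b\pi'=\pi$. Each $w$ in the statement gives such an embedding. We prove the converse.

The lift $\varphi$ extends uniquely to $U$, and it commutes with every $b$. The derivations $\partial_j=q_j\,\partial/\partial q_j$ also extend uniquely, and satisfy $\partial_j\varphi=p\varphi\partial_j$.

Fix $b$ and $i$, and put $y=b(q_i)$. From $\varphi(y)=y^p$ we find that $w_{ij}=\partial_jy/y$ is fixed by $\varphi$. Hence $w_{ij}\in\mathbb Z_p$. The element
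$$c=y\Big/\prod_jq_j^{w_{ij}}$$
is killed by every $\partial_j$.

The $q_j$ form a $p$-basis of $U/p$, so $U=\bigoplus_{0\le\alpha_j<p}\varphi(U)q^\alpha$. On this decomposition
$$\partial_j\bigl(\varphi(u)q^\alpha\bigr)=\varphi\bigl((\alpha_j+p\partial_j)u\bigr)q^\alpha .$$
The operator $\alpha_j+p\partial_j$ is injective when $\alpha_j\ne0$. Therefore $c=\varphi(c')$, where $c'$ is again killed by every $\partial_j$. Iterating, the reduction $\bar c$ is a $p^N$th power in $U/p$ for all $N$.

The integral closure of $C/p$ in $U/p$ is a complete Noetherian local domain, say with maximal ideal $\mathfrak n$. The map $b$ sends $C/p$ into it by a finite, hence local, homomorphism. So $\bar c\in1+\mathfrak n$, and its $p^N$th roots also lie in $1+\mathfrak n$. It follows that $\bar c-1\in\bigcap_N\mathfrak n^{p^N}=0$.

Thus $b$ agrees modulo $p$ with the substitution $w=(w_{ij})$. By $(*)$ we have $w\pi'=\pi$, and comparing Jacobians shows that $w$ is invertible. Embeddings of unramified extensions are determined modulo $p$, so $b=w$.

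Taking $\pi'=\pi$ gives $|W|=\deg\pi$. Hence $\pi(D)$ and $C^W$ have the same fraction field. They are equal because $D$ is normal. ∎

## 5. Torsion points

In this section we construct a chart for a nondegenerate $\mathbb T$-algebra $A=\mathcal O[[x_1,\dots,x_r]]$.

For a field $L$ over $\mathcal O$, a **torsion point** is an $L$-algebra map $\xi\colon L\otimes A\to L$ that kills $\Psi^j(I)$ for some $j$. For $\mathcal B$, these are the usual torsion points of $\mathbb G^r$.

The completion of $L\otimes A$ at a torsion point is a power series ring over $L$ on the elements $x_i-\xi(x_i)$. To see this, note that $\Psi^j(I)A$ contains a distinguished polynomial $f_i(x_i)$ for each $i$. By Weierstrass division, $A$ and $\mathcal O[x_1,\dots,x_r]$ have the same quotients by the powers of $(f_1,\dots,f_r)$.

For $L=\bar K$, the same argument shows that the completion $D_\xi$ of $A_\Lambda$ at $\xi$ is a power series ring over $\Lambda$. The Frobenius lift $\varphi$ extends to it. At the origin we obtain $D=\Lambda[[x_1,\dots,x_r]]$.

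The Taylor expansion map
$$\bar K\otimes A\longrightarrow D_\xi/p\quad\text{is injective.}\tag{2}$$
Indeed, for $K'/K$ finite, $K'\otimes A$ is a Noetherian subring of $K'[[x_1,\dots,x_r]]$, hence a domain. Krull's intersection theorem then applies.

**Proposition 5.1.** *If $A$ is nondegenerate, then every nonzero $a\in A/p$ is nonzero at some torsion point with values in $\bar K$.*

*Proof.* Factoring multiplication by $p$ through Frobenius gives
$$\Psi(x_i)\equiv v_i(x_1^p,\dots,x_r^p)\pmod p,\qquad v_i\in A/p.$$
Here $v_i\equiv x_i^{p^{n-1}}\pmod{\mathfrak m}$. By Lemma 2.1, the Jacobian $\delta\in\mathcal O/p$ of $v$ at the origin is nonzero.

Specialize along $u_i\mapsto\tau^{e_i}$, choosing positive weights $e_i$ for which $a$ and $\delta$ stay nonzero. This is possible because a nonzero power series has a unique monomial of least weight for suitable weights. The specialization commutes with $\sigma$. So $\Psi$ induces a finite free endomorphism of $R=k[[\tau,x_1,\dots,x_r]]$.

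Let $X=\operatorname{Spec}R[1/\tau]$, and let $o\in X$ be the point $x=0$. Let $Z$ be the closure of $\bigcup_j\Psi^{-j}(o)$. We will show that $Z=X$.

Since $\Psi$ is open, $\Psi^{-1}(Z)=Z$. Since $\Psi$ is finite, flat and surjective, it permutes the generic points of $Z$, and these have no other preimages. Choose such a point $\eta$ and an integer $m\ge1$ with $\Psi^{-m}(\eta)=\{\eta\}$. The closure of $\eta$ is stable under $\Psi^m$ and contains an iterated preimage of $o$. So it contains $o$.

Put $R'=R/\eta$, let $\kappa$ be its fraction field, and write $\dim R'=d+1$. Let $e$ be the degree of $\Psi^m$ on $\kappa$. The rank of a module is at most its number of generators, so
$$e^i\le\dim_k R'/\bigl(\tau,x_1^{p^{nmi}},\dots,x_r^{p^{nmi}}\bigr)=O(p^{nmid}).$$
Letting $i$ grow gives $e\le p^{nmd}$.

For a lower bound, factor $\Psi^m$ as a composite $X\xrightarrow{\Phi}X\xrightarrow{v^{(m)}}X$. The map $\Phi$ raises each $x_i$ to the power $p^m$ and fixes $k[[\tau]]$. The map $v^{(m)}$ is a composite of Frobenius twists of $v$. It is finite flat of degree $p^{(n-1)mr}$, and étale at $o$ because $\delta\ne0$.

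Since $\Phi$ is a homeomorphism, $\Phi(\eta)$ is the only preimage of $\eta$ under $v^{(m)}$. It specializes to $o$, so $v^{(m)}$ is étale there. The corresponding residue field extension therefore has degree $p^{(n-1)mr}$. The extension induced by $\Phi$ is $\kappa/\kappa^{p^m}(\tau)$. Its degree is at least $p^{md}$, because $[\kappa:\kappa^{p^m}]=p^{m(d+1)}$ by Noether normalization. Hence
$$(n-1)mr+md\le nmd .$$
As $n\ge2$, this gives $d\ge r$, and so $Z=X$.

It follows that $a$ is not nilpotent in $A/(p,\Psi^j(I))$ for some $j$. This ring is finite free over $\mathcal O/p$, so it embeds in its base change to $\bar K$. Thus $a$ is nonzero at one of its $\bar K$-points. ∎

**Proposition 5.2.** *If $A$ is nondegenerate, then $D$ admits a chart.*

*Proof.* The lift $\varphi$ is defined on $A_{\Lambda_0}$. So the determinant $h$ of Section 4 lies in $K\otimes A$, and it is nonzero. Clear its denominator and apply Proposition 5.1. We obtain a torsion point $\xi$, killing some $\Psi^j(I)$, with $h(\xi)\ne0$. Then $D_\xi$ is ordinary, and Lemma 4.1 identifies it with $C$.

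The lift $\varphi$ is injective on $A_\Lambda\subset D$. So $V$ commutes with $\varphi$, and $\Psi^j=\varphi^jV^j$. In particular,
$$\Psi^j(x_i)\equiv V^j(x_i)^{p^j}\pmod p.$$
Thus $V^j$ induces a local equivariant map $D\to D_\xi$. It is finite, because $A/\Psi^j(I)A$ is finite over $\mathcal O$. Its Jacobian modulo $p$ is an element of $\bar K\otimes A$ that is nonzero at the origin, by Lemma 2.1. By (2), it is nonzero in $D_\xi/p$.

This map is semilinear for an automorphism of $\Lambda$ commuting with $\varphi$. Applying the inverse automorphism to the coefficients of $C$ gives a chart. ∎

## 6. The algebra is a ring of invariants

We now descend the chart to $\mathcal O$. Let $I_{\mathcal B}$ be the augmentation ideal of $\mathcal B$.

The completion of $\mathcal B_\Lambda$ at the origin is ordinary, by the description of $\omega_\Lambda$. In rank one, choose a coordinate $q$ as in Lemma 4.1. The series $q(y+_{\mathbb G}y')$ and $q(y)q(y')$ both solve $\varphi(q)=q^p$ and have the same linear term, so they are equal. Taking $q_i=q(y_i)$ therefore identifies the completion with $C$, compatibly with $GL_r(\mathbb Z_p)$. Let $J\subset C$ be the augmentation ideal.

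*Proof of Theorem A.* Suppose that $A$ is nondegenerate. By Propositions 5.2 and 4.2, there is a chart $\pi$ identifying $D$ with $C^W$ for a finite group $W$. It preserves augmentations, by their uniqueness.

The monomials in the elements $\log q_i$ of degree less than $N$ form a basis of $(C/J^N)[1/p]$. A monomial of degree $d$ is multiplied by $p^d$ under $\varphi$. So each $\mathcal B/I_{\mathcal B}^N$ is cellular.

The group $W$ fixes $J$ and acts transitively on the primes of $C$ above $ID$. Hence for every $N$ there is an $N'$ with
$$J^{N'}\subset I^NC[1/p].\tag{3}$$
Since $C$ is faithfully flat over $D$, the module $(D/I^ND)[1/p]$ is a subquotient of $(C/J^{N'})[1/p]$. Together with Lemma 2.1, this shows that $A/I^N$ is cellular.

By Corollary 3.4, $\pi$ descends to compatible maps of isogeny modules $A/I^N\to\mathcal B/I_{\mathcal B}^N$. Their limit is a map $A\to\mathcal B$. It is multiplicative, injective and $W$-invariant, since these properties can be checked inside $C$. We have thus embedded the $\mathbb T$-algebra $A$ in $\mathcal B^W$.

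For surjectivity, consider the averaging operator
$$\rho=\frac1{|W|}\sum_{w\in W}w\colon C[1/p]\longrightarrow D[1/p].$$
By (3), it induces equivariant maps $(C/J^{N'})[1/p]\to(D/I^ND)[1/p]$. By Corollary 3.4, these are defined over $\mathcal O[1/p]$.

Let $b\in\mathcal B^W$. Its image in $C^W=D$ is a power series in the $x_i$ with coefficients in $\Lambda$. That image equals $\rho(b)$, so its coefficients also lie in $\mathcal O[1/p]$. By (1) they lie in $\mathcal O$. Hence $b\in A$.

Conversely, suppose that $A=\mathcal B^W$ is a power series ring. Then $\mathcal B$ is free of rank $|W|$ over $A$. The geometric fiber above the origin is a single $W$-orbit, so it is supported at the origin. After any base change to $\bar K$, the completion $\bar K[[y]]$ is therefore free of rank $|W|$ over $\bar K[[x]]$.

For $H$ étale, $P_H$ is an isomorphism on $\bar K[[y]]$. By multiplicativity of degrees, it has degree one on $\bar K[[x]]$, and so it is an isomorphism there too. By Lemma 2.1, $A$ is nondegenerate.

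Finally, $W$ acts faithfully on $\mathcal B/p$. So $A\subset\mathcal B$ is étale at the generic point of $\mathcal B/p$, and it induces a chart. An isomorphism $\mathcal B^W\to\mathcal B^{W'}$ gives a second chart for the same ring $D$. By Proposition 4.2, the isomorphism is the restriction of some $w\in GL_r(\mathbb Z_p)$. Galois theory gives $wWw^{-1}=W'$, and shows that $w$ is unique up to right multiplication by $W$. ∎

## 7. Realization by spaces

It remains to decide for which $W$ the invariants form a power series ring. Write $L=\mathbb Z_p^r$ for the lattice of $T$.

**Lemma 7.1.** *Suppose that $\mathcal B^W$ is a power series ring. Let $Z\subset L\otimes\mathbb Q_p/\mathbb Z_p$ be a subgroup generated by at most $n$ elements. Then the pointwise stabilizer $W_Z$ is generated by reflections. In particular, $W$ is a reflection group.*

*Proof.* Let $\Omega$ be an algebraic closure of the fraction field of $\mathcal O$. Since $\mathbb G(\Omega)\cong(\mathbb Q_p/\mathbb Z_p)^n$, an $n$-tuple generating $Z$ is a torsion point $z$ of $\mathcal B$, with stabilizer $W_Z$. Its image is a torsion point of $\mathcal B^W$.

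By Section 5, the completions at both points are power series rings over $\Omega$. The lower one is the ring of $W_Z$-invariants of the upper one. The tangent representation at $z$ is $L\otimes\Omega$. The Chevalley–Shephard–Todd theorem gives the result. ∎

We use the following results on $p$-compact groups.

- Connected $p$-compact groups are classified by their root data. Homotopy classes of equivalences of their classifying spaces are isomorphisms of root data modulo the Weyl group ([AGMV, Theorem 1.1], [AG, Theorem 1.2]). For odd $p$, the root datum is the pair $(W,L)$. For $p=2$, it is determined by $(W,L)$ when all coroots are primitive.
- Every finite $\mathbb Z_p$-reflection group is a product of one coming from a compact connected Lie group and of exotic factors [AGMV, §11]. For odd $p$, the exotic factors are realized by spaces with polynomial $\mathbb Z_p$-cohomology [AGMV, Theorem 1.2].
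- For $p=2$, the only exotic factor is the Weyl group $GL_3(\mathbb F_2)\times\{\pm1\}$ of $DI(4)$. It acts on $L/2$ with kernel $\{\pm1\}$. The ring $H^*(BDI(4);\mathbb F_2)$ is the Dickson algebra $\mathbb F_2[w_8,w_{12},w_{14},w_{15}]$ [DW1].
- A compact connected Lie group has no $p$-torsion in its homology if and only if every elementary abelian $p$-subgroup of rank at most two has connected centralizer ([Bo], [Ste, Theorem 2.28]).

Every $Y\in\mathcal P$ is the classifying space of a connected $p$-compact group. Its coroots are primitive, since $\pi_2Y$ is torsion-free.

**Lemma 7.2.** *Let $Y\in\mathcal P$ have maximal torus $T$ and Weyl group $W$. Then $E^0(Y)$ is a power series ring, and restriction identifies it with $\mathcal B^W$.*

*Proof.* We first show that the Atiyah–Hirzebruch spectral sequence for $K(n)^*(Y)$ has a polynomial final page, on generators of degrees $2d_1,\dots,2d_r$ with $\prod d_i=|W|$.

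If $Y$ has polynomial $\mathbb Z_p$-cohomology, the spectral sequence collapses. The formula for $\prod d_i$ holds because the rational cohomology is $\mathbb Q_p[L]^W$ [DW2].

For a factor $BDI(4)$ at $p=n=2$, the first differential is the Milnor primitive $Q_2$. It sends $w_8$ to $w_{15}$ and kills the other three generators. Its homology is $\mathbb F_2[w_8^2,w_{12},w_{14}]$. This is even, so there are no further differentials. Moreover $8\cdot6\cdot7=336$, which is the order of the Weyl group.

In all cases $K(n)^*(Y)$ is even. So $E^0(Y)$ is pro-free with the corresponding reduction modulo $\mathfrak m$ [HS, Proposition 8.4], and it is a power series ring on lifts $x_i$ of these generators.

The ring $H^*(BT;\mathbb F_p)$ is finite over $H^*(Y;\mathbb F_p)$ [DW2], and each class $w_{15}$ restricts to zero. So the leading forms of the $x_i$ in $\mathcal B/\mathfrak m\mathcal B$ are a system of parameters of degrees $d_i$. Therefore $\mathcal B$ is free of rank $\prod d_i=|W|$ over $E^0(Y)$. The normal ring $E^0(Y)$ is contained in $\mathcal B^W$ and has the same fraction field, so the two are equal. ∎

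*Proof of Theorem B.* By Lemma 7.2 and Theorem A, each $Y\in\mathcal P$ gives a nondegenerate structure. Equivalences of these spaces and isomorphisms of their $\mathbb T$-algebras are both classified by isomorphisms of the pairs $(W,L)$, modulo the Weyl group. This proves the statement about isomorphisms.

Now let $A=\mathcal B^W$ be nondegenerate. By Lemma 7.1, $(W,L)$ is a reflection group. Split it into exotic factors and a factor coming from a compact connected Lie group $G$. Assigning to each reflection a primitive coroot again gives a root datum, so we may choose $G$ to have primitive coroots. A reflection $s_\alpha$ then fixes an element $v$ of the maximal torus of $G$ if and only if $\alpha(v)=1$.

Let $Z$ be an elementary abelian $p$-subgroup of this torus, of rank at most two. Since $n\ge2$, Lemma 7.1 shows that its stabilizer in the Weyl group of $G$ is generated by the $s_\alpha$ with $\alpha(Z)=1$. This says that the centralizer of $Z$ is connected.

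Every element of $G$ lies in a maximal torus. Because elements of order $p$ have connected centralizers, so does every elementary abelian $p$-subgroup of rank two. Thus all such subgroups have connected centralizers. By the theorem of Borel and Steinberg, $G$ has no $p$-torsion in its homology, and $H^*(BG;\mathbb Z_p)$ is polynomial.

For odd $p$, the exotic factors are realized in $\mathcal P$. For $p=n=2$, they are realized by copies of $BDI(4)$. For $p=2$ and $n\ge3$, there are none. Indeed, the elements of order at most two in the torus of such a factor form a group on three generators. Its stabilizer in that factor is $\{\pm1\}$, which is not generated by reflections, contrary to Lemma 7.1.

So $(W,L)$ is the Weyl group of some $Y\in\mathcal P$, and $A\cong E^0(Y)$ by Lemma 7.2. ∎

The corollary follows. The group $GL_r(\mathbb Z_p)$ has finitely many conjugacy classes of finite subgroups, the stabilizer group acts on $E^0(Y)$, and the class $\mathcal P$ depends on $n$ only through $BDI(4)$.
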